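\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\Fb}{\overline{\mathbf{F}}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On Serre's conjecture for torsion crystalline local systems}
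\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be an open subset of the projective line over $\Q$. We prove an analogue of Serre's modularity conjecture for $U$ in large residue characteristic. Once the level and the range of weights are fixed, finitely many compatible systems account for all odd, geometrically irreducible, torsion crystalline $\Fb_p$-local systems of rank two with $p$ large. Those with a local monodromy of order divisible by $p$ occur, up to Tate twist, in the torsion of finitely many abelian schemes of $\GL_2$-type. We deduce that the deformation ring with fixed determinant is a ring of Witt vectors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Ser87}, Serre predicted that every odd irreducible two-dimensional mod $p$ representation of $G_\Q$ comes from a modular form, whose level and weight can be read off from the ramification. For torsion crystalline representations, his prediction takes the following form.

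\begin{conj}[cf.~\cite{Ser87}, \cite{Edi}]\label{conj:Serre}
Let $\bar\rho\colon G_\Q\to\GL_2(\Fb_p)$ be odd and irreducible, with prime-to-$p$ conductor $N$. Suppose $\bar\rho$ is torsion crystalline at $p$ with Hodge--Tate weights in $[0,r]$, where $r<p-2$. Then a Tate twist of $\bar\rho$ comes from a mod $p$ cuspidal eigenform of level $N$ and weight at most $r+1$.
\end{conj}

This is a theorem of Khare--Wintenberger and Kisin (\cite{KW}, \cite{Kis}). It implies that for fixed $N$ and $r$, finitely many compatible systems give all such $\bar\rho$ with $p$ large.

For $p$-adic local systems on a variety over a number field, Liu--Zhu formulated a relative Fontaine--Mazur conjecture (\cite{LZ}, see also \cite{Pet}). With this motivation, Moon studied torsion crystalline local systems and constructed the crystalline locus in their deformation spaces (\cite{Moo}). Two global questions then arise. Does a torsion crystalline local system lift to characteristic zero, and does it come from geometry? We answer the first question for odd rank two local systems on open subsets of $\mathbf{P}^1_\Q$ when $p$ is large, and the second when there is also a point of unipotent degeneration.

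Let $D\in\Z[t]$ be separable of degree $d\geq1$, and let $U=\mathrm{Spec}\,\Q[t,1/D]$. Let $N$ be an even positive integer divisible by the leading coefficient and the discriminant of $D$, and put $\cU=\mathrm{Spec}\,\Z[t,1/ND]$. Let $\Lb$ be an $\Fb_p$-local system of rank two on $U$, with $p\nmid N$. We say that $\Lb$
\begin{itemize}
\item is \emph{odd} if complex conjugation has determinant $-1$ on the stalks at large positive $t\in\Q$;
\item has \emph{level $N$} if it extends to $\cU[1/p]$ and, for each prime $q\mid N$, wild inertia at $q$ acts on the stalk at each $t\in U(\Q)$ through a group of order at most $N$;
\item is \emph{torsion crystalline with Hodge--Tate weights in $[0,r]$} if, on the generic fiber of the $p$-adic completion of $\cU$, a model of $\Lb$ over a finite field is a quotient of two lattices in a crystalline local system with these weights, as in \cite{Moo}.
\end{itemize}
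Oddness at any other real point can be brought to this form by changing the coordinate. If $A\to U$ is an abelian scheme of $\GL_2$-type, then for a suitable $N$ its $\mathfrak{p}$-torsion has these three properties, with $r=1$, for almost all primes $\mathfrak{p}$ of its endomorphism field.

\begin{thm}[Thm.~\ref{thm:main}]\label{thm:intro}
Fix $D$, $N$ and $r$. There are an integer $p_0$, finitely many compatible systems on $U$, and finitely many abelian schemes of $\GL_2$-type over $U$, with the following properties. Let $p>p_0$, and let $\Lb$ be an odd geometrically irreducible $\Fb_p$-local system of rank two and level $N$ which is torsion crystalline with Hodge--Tate weights in $[0,r]$.
\begin{enumerate}
\item $\Lb$ is the reduction of a $p$-adic member $L$ of one of the compatible systems.
\item If the local monodromy of $\Lb$ at some puncture has order divisible by $p$, then $\Lb$ is a Tate twist of $A[\mathfrak{p}]\otimes\Fb_p$ for one of the abelian schemes $A$ and some $\mathfrak{p}\mid p$.
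\end{enumerate}
\end{thm}

\noindent No lift of $\Lb$ is assumed to exist, and there is no condition on its field of definition. As an application, we determine the deformation ring.

\begin{thm}[Thm.~\ref{thm:ring}]\label{thm:ring-intro}
For $p_0$ large enough, let $\Lb$ be as in Theorem~\ref{thm:intro} and defined over a finite field $k$. Its universal deformation ring with determinant $\det L$ is $W(k)$, and every $p$-adic lift of $\Lb$ on $U$ is a twist of $L$ by a character of $G_\Q$. In case (2), the universal deformation is crystalline and of geometric origin.
\end{thm}

The closest earlier results are the following. Over finite fields, de Jong proved that geometrically irreducible rank two local systems lift (\cite{dJ}), and Cadoret studied local systems with ultraproduct coefficients (\cite{Cad}). The lifting problem for fundamental groups is also the subject of the recent preprint \cite{Lift}. Over number fields, Snowden--Tsimerman and Krishnamoorthy--Yang--Zuo construct an abelian scheme from a given $\ell$-adic sheaf of rank two with infinite monodromy at a puncture, provided that its Frobenius traces lie in a number field (\cite{ST}, \cite{KYZ}). Shimizu constructs companions of certain given $\ell$-adic sheaves under the same proviso (\cite{Shi17}). He derives the proviso from the generalized Riemann hypothesis and conjectures on geometric Galois representations (\cite{Shi20}). Here both the sheaf and the number field have to be produced from mod $p$ information.

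\begin{rem}
We do not prove the relative Fontaine--Mazur conjecture in general. We work on $\mathbf{P}^1_\Q$ because we apply Conjecture~\ref{conj:Serre} to many stalks, and our $p_0$ is not effective. The monodromy hypothesis in (2) is needed only to apply \cite{KYZ}; we do not know whether the other compatible systems in (1) come from geometry.
\end{rem}

\noindent\textbf{Strategy of the proof.} Consider a sequence of local systems $\Lb$ with $p\to\infty$. Along an ultrafilter, de Jong's theorem gives a compatible system on each fiber of $\cU\to\mathrm{Spec}\,\Z$, and Conjecture~\ref{conj:Serre} gives a modular form $f_t$ for each large integer $t$. These agree wherever a section meets a fiber. We first show that all the adjoint traces lie in one number field. This is an induction on the residue characteristic, in the spirit of \cite{Shi20}. In place of the Riemann hypothesis we average over $t$, using Linnik's amplification in the automorphic form of Duke--Kowalski (\cite{DK}). We then glue the Galois representations of the $f_t$ into a local system by Hilbert irreducibility, adapting the method of Wiesend and Drinfeld (\cite{Dri}). To compare its reduction with $\Lb$, we need a prime of good reduction which does not depend on $p$. We find one by a count of vanishing cycles similar to that of Raynaud (\cite{Ray}).\\

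\noindent\textbf{Outline.} Section 2 collects what we need over finite fields. Section 3 introduces modular trace data and bounds their trace fields, and Section 4 shows that they come from compatible systems. Theorem~\ref{thm:intro} is proved in Section 5, and Theorem~\ref{thm:ring-intro} in Section 6.\\

\noindent\textbf{Notation and convention.} We regard $\Qb$ as a subfield of $\mathbf{C}$, and $\iota$ denotes an embedding $\Qb\to\Qb_\ell$ for some prime $\ell$. Frobenius elements are arithmetic. The cyclotomic character $\varepsilon$ has weight one, and $\ad$ denotes the trace zero adjoint. Put $\Delta=\pi_1(U_{\Qb})$. Fix a positive integer $t_0$ larger than the real roots of $D$. Each integer $t\geq t_0$ gives a section $s_t\colon G_\Q\to\pi_1(U)$. The letter $v$ denotes a prime not dividing $N$, and $U_v$, $U_{\bar v}$ are the fibers of $\cU$ over $\F_v$, $\Fb_v$.

A \emph{compatible system} on $U$ is a family $(L_\iota)$, indexed by all $\iota$, of geometrically irreducible lisse $\Qb_\ell$-sheaves of rank two on $\cU[1/M\ell]$. We require that $\det L_\iota=\iota\eta\cdot\varepsilon^w$ and $\tr(\Frob_x|L_\iota)=\iota a(x)$ at closed points $x$. Here the integers $M$ and $w$, the finite order character $\eta$, and the function $a$ with values in a number field do not depend on $\iota$.

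\section{Local systems over finite fields}

The boundary of $\cU_{\Z_v}$ in $\mathbf{P}^1_{\Z_v}$ is \'etale over $\Z_v$. We use the following consequences of Abhyankar's lemma and tame specialization without further comment (\cite[Exp.~XIII]{SGA1}). We have $\pi_1(\cU_{\Z_v})=\pi_1^{\mathrm{tame}}(U_v)$. The map $\Delta\to\pi_1^{\mathrm{tame}}(U_{\bar v})$ is surjective, and is an isomorphism on prime-to-$v$ quotients. For $t\in U(\Q_v)$, the inertia group of $\Q_v$ maps into a local monodromy group at a puncture, and it maps trivially if $t\in\cU(\Z_v)$.

\begin{lem}\label{lem:qu}
The eigenvalues of a local monodromy of a rank two local system on $U$, with coefficients in $\Fb_p$ or $\Qb_\ell$, are roots of unity whose order $m$ satisfies $\varphi(m)\leq2d$.
\end{lem}

\begin{proof}
The residue field $F$ of the puncture has degree at most $d$. A generator of local monodromy is conjugate to its $c$-th power for every $c$ in the image of $G_F\to\widehat{\Z}^\times$. So the orbit of an eigenvalue under this subgroup of index at most $d$ has at most two elements.
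\end{proof}

Fix an integer $w\geq0$ and a finite order character $\eta\colon\pi_1(\cU)\to\Qb^\times$.

\begin{defn}
A \emph{cuspidal function at $v$} is a $\Qb$-valued function $a$ on the closed points of $U_v$ with the following property. For every $\iota$ with $\ell\neq v$, there is a tame geometrically irreducible lisse sheaf $L_{v,\iota}$ of rank two on $U_v$ with determinant $\iota\eta\cdot\varepsilon^w$ and Frobenius traces $\iota a$.
\end{defn}

The next statement follows from the Langlands correspondence for $\GL_2$, due to Drinfeld, and the finiteness of the set of cuspidal representations with given central character and bounded conductor.

\begin{thm}[cf.~{\cite[Thm.~VI.9, VII.6]{Laf}}]\label{thm:Dr}
The trace function of a tame geometrically irreducible lisse sheaf of rank two on $U_v$ with determinant $\iota\eta\cdot\varepsilon^w$ is $\iota a$ for a cuspidal function $a$. There are finitely many cuspidal functions at $v$, and the corresponding sheaves are pure.
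\end{thm}

\begin{thm}[cf.~{\cite[Thm.~1.2, 3.5]{dJ}}]\label{thm:dJ}
Let $p\nmid2v$ and $\iota\colon\Qb\to\Qb_p$. Every tame geometrically irreducible rank two $\Fb_p$-local system on $U_v$ whose determinant is the reduction of $\iota\eta\cdot\varepsilon^w$ is the reduction of some $L_{v,\iota}$.
\end{thm}

\noindent Indeed, de Jong shows that the deformation ring with this determinant is finite flat, and any lift is tame because $p\neq v$.

Whether a finite \'etale cover trivializes $L_{v,\iota}$ geometrically can be read off from the $L$-function of the pullback. So finiteness of the geometric monodromy group, and its order when finite, do not depend on $\iota$. We call $a$ \emph{large} if this group is infinite. Its Zariski closure then contains $\SL_2$ by \cite[Cor.~1.3.9]{Del80}. Write $z(x)$ for the ratio of the two Frobenius eigenvalues at $x$, defined up to inversion, and put
\[
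\theta(x)\coloneqq\frac{a(x)^2}{\eta(\Frob_x)\,|\kappa(x)|^w}-1=1+z(x)+z(x)^{-1}\in[-1,3].
\]
This is the trace function of $\ad L_{v,\iota}$.

\begin{lem}\label{lem:equi}
Let $a,a'$ be large cuspidal functions at $v$. Let $m\geq1$ and $\delta>0$, and suppose $v$ is large in terms of $d,m,\delta$.
\begin{enumerate}
\item For any set $C$ of $m$ numbers, $\theta(x)\in C$ for at most $\delta v$ points $x\in\cU(\F_v)$.
\item $\sum_{x\in\cU(\F_v)}\theta(x)=O_d(\sqrt v)$.
\item Either $a'=\chi a$ for a character $\chi$ of $\pi_1(U_v)$ with $\chi^2=1$, or $\theta'\neq\theta$ at no fewer than $v/9$ points of $\cU(\F_v)$.
\item If $a'=a$ on $\cU(\F_v)$, then $a'=a$.
\end{enumerate}
\end{lem}

\begin{proof}
For a tame sheaf of rank $n$, pure of weight zero and without geometric invariants, the sum of the traces over $\cU(\F_v)$ is at most $nd\sqrt v$ in absolute value. This follows from \cite{Del80} and the Grothendieck--Ogg--Shafarevich formula. Applied to $\mathrm{Sym}^{2j}\otimes\det^{-j}$, it gives (2), and it shows that the values of $\theta$ equidistribute as $v\to\infty$ for a measure without atoms, uniformly in $a$. This gives (1).

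If the two adjoint sheaves are not geometrically isomorphic, then $\sum(\theta-\theta')^2=2v+O_d(\sqrt v)$, and each term is at most $16$. Otherwise the two projective representations agree, after conjugation, on the geometric fundamental group. This subgroup is normal and its image has trivial centralizer, so they agree everywhere. This proves (3).

In (4), we have $v^{-w}\sum a\overline{a'}=\sum(1+\theta)=v+O_d(\sqrt v)$. So the sheaves are geometrically isomorphic and differ by a character of $G_{\F_v}$. It is trivial since $a$ does not vanish identically on $\cU(\F_v)$.
\end{proof}

\section{Modular trace datum}\label{sec:datum}

Given a cuspidal function at every $v\nmid N$, we write $a(t,v)$ and $\theta(t,v)$ for the values at $t\bmod v$, when $v\nmid ND(t)$.

\begin{defn}\label{def:datum}
A \emph{modular trace datum} consists of $w$, $\eta$ and a large cuspidal function at every $v\nmid N$, subject to the following condition. There is a power $N_1$ of $N$ such that for each integer $t\geq t_0$, one of the following holds.
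\begin{enumerate}
\item[(i)] There are an integer $h\geq0$ and a cuspidal newform $f_t=\sum c_nq^n$ of weight $w+1-2h\geq1$, character $\eta\circ s_t$ and level dividing $N_1D(t)^2$, with $a(t,v)=v^hc_v$ for all $v\nmid ND(t)$.
\item[(ii)] $w$ is even, and there are Dirichlet characters $\chi_1,\chi_2$ of order at most $N_1$, unramified outside $ND(t)$, with $\chi_1\chi_2=\eta\circ s_t$ and $a(t,v)=v^{w/2}(\chi_1(v)+\chi_2(v))$ for all $v\nmid ND(t)$.
\end{enumerate}
We call $t$ \emph{typical} if (i) holds and $f_t$ has weight at least two and no nontrivial self-twist.
\end{defn}

Fix a modular trace datum. Implied constants in this section may depend on it. Our goal is the following.

\begin{prop}\label{prop:field}
The values of $\theta$ at all closed points of $\cU$ lie in one number field.
\end{prop}

We begin with three estimates on the integers $t\in(T,2T]$, as $T\to\infty$. Put $R=T^{1/4}$.

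\begin{lem}\label{lem:sieve}
\begin{enumerate}
\item Given sets $C_v$ of at most $m$ numbers, there are $O_m(T^{1/2}\log T)$ integers $t$ with $\theta(t,v)\in C_v$ for all $v\nmid ND(t)$.
\item Let $\cQ$ be a set of primes in $(R,2R]$, and let $\beta_v\colon\F_v\to[0,4]$ have mean $\mu_v$ for $v\in\cQ$. Then $|\sum_{v\in\cQ}(\beta_v(t)-\mu_v)|\leq|\cQ|/20$ for all but $O(T/|\cQ|+T^{1/2})$ integers $t$.
\item All but $o(T)$ integers $t$ are typical.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), Lemma~\ref{lem:equi}(1) shows that $t$ avoids at least half of the classes modulo each large $v$. We apply the large sieve \cite[Thm.~7.14]{IK} with the primes $v\leq T^{1/2}$. In (2), the Chinese remainder theorem bounds the sum over $t$ of the squares by $O(T|\cQ|+R^2|\cQ|^2)$, and we apply Chebyshev's inequality.

We prove (3). In case (ii), the values $\theta(t,v)$ lie in a fixed finite set. The same holds if $f_t$ has weight one and no self-twist, since its projective image is $A_4$, $S_4$ or $A_5$ by \cite{DS}. These $t$ are covered by (1).

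Suppose now that $f_t$ has a self-twist $\chi\neq1$. Then $\chi$ is quadratic, its conductor $c$ divides $4ND(t)$, and $\chi(v)=1$ unless $v\mid ND(t)$ or $\theta(t,v)=-1$. Let $\cQ$ consist of all primes in $(R,2R]$. By (2) and Lemma~\ref{lem:equi}(1), after discarding $o(T)$ values of $t$ we have
\[
\sum_{v\in\cQ}\chi(v)\geq\tfrac45|\cQ|.
\]
Put $j=8d+1$, so that $c^2\leq R^j$ for $T$ large. The multiplicative large sieve \cite[Thm.~7.13]{IK}, applied to the $j$-th power of this sum, shows that there are $O((\log T)^j)$ such characters. Each has $c\geq(\log T)^{4j}$ by the Siegel--Walfisz theorem. The number of $t$ with $c\mid4ND(t)$ is
\[
O\big((T/c+1)c^{1/(2d)}\big)=O(Tc^{-1/2}+T^{1/2}).
\]
Summing over $\chi$ gives $o(T)$.
\end{proof}

The next lemma recovers $a$ from $\theta$ at enough primes.

\begin{lem}\label{lem:sign}
There are a number field $E_0$ containing the values of $\eta$, and a set $\mathcal{P}$ of primes of positive natural density, with the following property. If $v\in\mathcal{P}$ and $\sigma\in\mathrm{Gal}(\Qb/E_0)$ fixes $\theta$ on $U_v$, then $\sigma$ fixes $a$ on $U_v$.
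\end{lem}

\begin{proof}
Let $\alpha_1,\ldots,\alpha_d$ be the roots of $D$, and choose a large prime $v_0$ which splits in $\Q(\alpha_1,\ldots,\alpha_d)$. By Weil's bound, each $e\in\{\pm1\}^d$ is the vector of Legendre symbols of $x-\alpha_1,\ldots,x-\alpha_d$ for some $x\in\cU(\F_{v_0})$. By Lemma~\ref{lem:sieve}(3), we can lift $x$ to a typical integer $t_e$. Let $E_0$ be generated by the values of $\eta$ and the coefficients of the $f_{t_e}$.

Let $\mathcal{P}$ consist of the large primes $v$ which have the same Frobenius class as $v_0$ in the field generated by all $\sqrt{t_e-\alpha_i}$, and for which all $a(t_e,v)$ are nonzero. The last condition removes a set of density zero by \cite[Thm.~15]{Ser81}. For $v\in\mathcal{P}$, the points $t_e\bmod v$ again realize all sign vectors.

If $\sigma$ fixes $\theta$ on $U_v$, then $\sigma a=\chi a$ by Lemma~\ref{lem:equi}(3). The character $\chi$ is the Kummer character of $c\prod_{i\in J}(t-\alpha_i)$ for some $c\in\F_v^\times$ and some subset $J$. It takes the value $1$ at every $t_e$. Hence $J$ is empty and $c$ is a square.
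\end{proof}

Let $\sigma\in\mathrm{Gal}(\Qb/E_0)$. For typical $t$, let $\pi_t$ and $\pi_t^\sigma$ be the unitary automorphic representations attached to $f_t$ and $\sigma f_t$. By Ramakrishnan's theorem \cite[Thm.~M]{Ram},
\[
\Pi_t\coloneqq\pi_t\boxtimes(\pi_t^\sigma)^\vee
\]
is automorphic on $\GL_4$, and it is cuspidal unless $\pi_t^\sigma$ is a twist of $\pi_t$. Its central character is trivial. Let $b_t$ be the multiplicative function, supported on squarefree integers prime to $ND(t)$, with
\[
b_t(v)=v^{-w}\,a(t,v)\,\overline{\sigma a(t,v)}.
\]
This is the trace of the Satake parameter of $\Pi_t$ at $v$, whose eigenvalues have absolute value one.

\begin{lem}\label{lem:RS}
There is a positive integer $B$, independent of $\sigma$, with the following property. Let $W$ be a smooth function with compact support in $(0,\infty)$. If $t,t'\in(T,2T]$ are typical and $\Pi_t,\Pi_{t'}$ are cuspidal and not isomorphic, then for $X\geq1$,
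\[
\sum_nb_t(n)\overline{b_{t'}(n)}\,W(n/X)\ll_WT^BX^{3/4}.
\]
\end{lem}

\begin{proof}
As the central characters are trivial, $\Pi_t$ is not a twist of $\Pi_{t'}$ by a power of the norm. So the completed $L$-function of $\Pi_t\times\Pi_{t'}^\vee$ is entire, is bounded in vertical strips, and satisfies a functional equation (\cite{MW}, \cite{GS}). Its conductor is $T^{O(1)}$ by two applications of \cite{BH}, and its archimedean factor belongs to a fixed finite set. The reciprocal of its factor at a prime $q$ is a product of at most $16$ terms $1-\gamma q^{-s}$ with $|\gamma|\leq q$, by \cite{JS}.

The Phragm\'en--Lindel\"of principle now gives the bound $(T(1+|s|))^{O(1)}$ on $\mathrm{Re}\,s\geq3/4$ for the finite part of the $L$-function. The bound remains true after we remove the factors at the primes dividing $ND(t)D(t')$. The series $\sum b_t(n)\overline{b_{t'}(n)}n^{-s}$ is this partial $L$-function times an Euler product with factors $1+O(v^{-2\mathrm{Re}\,s})$. So it is holomorphic and obeys the same bound there. We conclude by Mellin inversion.
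\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
For each $v$, the values of $\theta$ on $U_v$ lie in a number field, because there are finitely many cuspidal functions at $v$. So it suffices to prove the following. Let $\sigma\in\mathrm{Gal}(\Qb/E_0)$, and suppose $T$ is the least prime such that $\sigma$ does not fix $\theta$ on the fiber $U_T$. Then $T$ is bounded independently of $\sigma$.

Assume $T$ is large. By Lemma~\ref{lem:equi}(3), at least $T/9$ integers $t\in(T,2T]$ satisfy $\sigma\theta(t,T)\neq\theta(t,T)$. If such a $t$ is typical, then $\Pi_t$ is cuspidal.

Put $\cQ=\mathcal{P}\cap(R,2R]$, so that $|\cQ|\gg R/\log T$. For $v\in\cQ$, the minimality of $T$ and Lemma~\ref{lem:sign} give
\[
b_t(v)=1+\theta(t,v)\in[0,4]\qquad(v\nmid D(t)).
\]
Thus $b_t(v)$ depends only on $t\bmod v$, and has mean $1+O(v^{-1/2})$. By Lemma~\ref{lem:sieve}(2) and (3), there are at least $T/10$ typical integers $t\in(T,2T]$ such that $\Pi_t$ is cuspidal and
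\begin{equation}\label{eq:amp}
\sum_{v\in\cQ}b_t(v)\geq|\cQ|/2.
\end{equation}

The exterior square of the Satake parameter of $\Pi_t$ is that of $\ad\pi_t\boxplus\ad\pi_t^\sigma$, and both summands are cuspidal by \cite{GJ}. So if $\Pi_{t'}\cong\Pi_t$, then $\ad\pi_{t'}$ is isomorphic to $\ad\pi_t$ or $\ad\pi_t^\sigma$ by \cite{JS}. For given $t$, this leaves $O(T^{1/2}\log T)$ values of $t'$ by Lemma~\ref{lem:sieve}(1). We can therefore choose a set $\mathcal{J}$ of $J\geq T^{1/3}$ of our integers for which the $\Pi_t$ are pairwise non-isomorphic.

Let $j=16(B+1)$ and $X=R^j$. Let $\mathcal{N}$ be the set of products of $j$ distinct primes in $\cQ$, and fix $W\geq0$ with $W\geq1$ on $[1,2^j]$. By (\ref{eq:amp}), for $t\in\mathcal{J}$ we have
\[
\sum_{n\in\mathcal{N}}b_t(n)\geq(|\cQ|/2-4j)^j/j!.
\]
Moreover $\sum_n|b_t(n)|^2W(n/X)\ll X(\log X)^{15}$, since $|b_t(v)|^2\leq16$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:RS} give
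\begin{align*}
J^2|\cQ|^{2j}&\ll|\mathcal{N}|\sum_nW(n/X)\Big|\sum_{t\in\mathcal{J}}b_t(n)\Big|^2\\
&\ll|\cQ|^j\big(JX(\log X)^{15}+J^2T^BX^{3/4}\big).
\end{align*}
Since $|\cQ|^j\gg X(\log T)^{-j}$ and $X^{1/4}=T^{B+1}$, we obtain
\[
(\log T)^{-j}\ll T^{-1/3}(\log T)^{15}+T^{-1}.
\]
No constant depends on $\sigma$, so $T$ is bounded.
\end{proof}

\section{Gluing of Galois representations}

We keep the modular trace datum of Section~\ref{sec:datum}. Let $E_1$ be a number field containing the values of $\theta$ and $\eta$, so that $a(x)^2\in E_1$ for all $x$.

Fix $\iota\colon\Qb\to\Qb_\ell$. For each $t\geq t_0$, Definition~\ref{def:datum} provides a semisimple representation $\rho_t$ of $G_\Q$, unramified outside $\ell ND(t)$, with Frobenius traces $\iota a(t,v)$. A finite extension of $\Q_\ell$ has only finitely many quadratic extensions. So all $\iota a(x)$ lie in one finite extension of $\Q_\ell$, and for the same reason all $\rho_t$ and all $L_{v,\iota}$ are defined over the ring of integers $\cO$ of one finite extension. Let $\F$ be its residue field.

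\begin{prop}\label{prop:glue}
There are a representation $\rho\colon\pi_1(U)\to\GL_2(\cO)$ with determinant $\iota\eta\cdot\varepsilon^w$, and a set $\mathcal{H}$ of integers $t\geq t_0$ of density one, such that $\rho\circ s_t\cong\rho_t$ over $\Qb_\ell$ for all $t\in\mathcal{H}$.
\end{prop}

\begin{proof}
Let $\Delta_1$ be the intersection of the kernels of all homomorphisms $\Delta\to\GL_2(\F)$. It is open, since $\Delta$ is finitely generated. Let $\Delta'$ be the quotient of $\Delta$ by the kernel of the map from $\Delta_1$ to its maximal pro-$\ell$ quotient. Every homomorphism $\Delta\to\GL_2(\cO)$ factors through $\Delta'$. Write $\pi_1(U)=\Delta\rtimes G_\Q$ using $s_{t_0}$. Let $G$ be the image of $G_\Q$ in $\mathrm{Aut}(\Delta')\times\GL_2(\cO)$, the second component being $\rho_{t_0}$, and put
\[
\Gamma\coloneqq\Delta'\rtimes G.
\]
Let $S$ be the set of primes dividing $\ell ND(t_0)|\GL_2(\F)|$. For $v\notin S$, the order of $\Delta'$ is prime to $v$, so $\pi_1(U_{\Q_v})\to\Gamma$ factors through $\pi_1^{\mathrm{tame}}(U_v)$. In particular, if $v\nmid D(t)$, the conjugacy class of $s_t(\Frob_v)$ in $\Gamma$ depends only on $t\bmod v$.

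The group $\Delta'$ is finitely generated and virtually pro-$\ell$, so $\mathrm{Aut}(\Delta')$ is virtually pro-$\ell$. Thus $G$ is virtually pro-$\ell$ and unramified outside $S$, hence finitely generated. It follows that $\Gamma$ has open Frattini subgroup. By Hilbert irreducibility (\cite[\S10.6, \S13]{Ser97}), the set $\mathcal{H}$ of integers $t\geq t_0$ for which $s_t\colon G_\Q\to\Gamma$ is surjective has density one.

We claim that $\rho_t$ is trivial on the kernel of $s_t\colon G_\Q\to\Gamma$. Let $g$ lie in this kernel and let $n\geq1$. Let $\Delta_n'\subset\Delta'$ be the intersection of the kernels of all homomorphisms to $\GL_2(\cO/\ell^n)$. By Chebotarev's theorem, there is a Frobenius element $\phi$ at a prime $v\notin S$, $v\nmid D(t)$, so close to $g$ that
\[
\rho_t(\phi)\equiv\rho_t(g),\qquad\rho_{t_0}(\phi)\equiv1\pmod{\ell^n},
\]
and $s_t(\phi)s_{t_0}(\phi)^{-1}\in\Delta$ maps into $\Delta_n'$. This last element acts trivially on $L_{v,\iota}$ modulo $\ell^n$, where we view $L_{v,\iota}$ as a representation of $\pi_1(U_{\Q_v})$. Hence
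\[
\tr\rho_t(g)\equiv\iota a(t,v)\equiv\iota a(t_0,v)\equiv2\pmod{\ell^n}.
\]
So $\rho_t$ has trace $2$ on the kernel. Its restriction to this normal subgroup is semisimple, and the claim follows.

For $t\in\mathcal{H}$, we thus have $\rho_t=\rho^{(t)}\circ s_t$ for a semisimple representation $\rho^{(t)}$ of $\Gamma$. Let $t,t'\in\mathcal{H}$ and $n\geq1$. All homomorphisms $\Gamma\to\GL_2(\cO/\ell^n)$ factor through one finite quotient $\Gamma_n$. Choose disjoint finite sets $P,P'$ of primes, outside $S$ and not dividing $D(t)D(t')$, such that $\{s_t(\Frob_v)\}_{v\in P}$ and $\{s_{t'}(\Frob_v)\}_{v\in P'}$ each meet every conjugacy class of $\Gamma_n$. Choose $t''\in\mathcal{H}$ congruent to $t$ modulo the primes in $P$ and to $t'$ modulo those in $P'$.

For $v\in P$, the elements $s_{t''}(\Frob_v)$ and $s_t(\Frob_v)$ are conjugate in $\Gamma$, and $a(t'',v)=a(t,v)$. Hence $\tr\rho^{(t'')}\equiv\tr\rho^{(t)}$ modulo $\ell^n$, and likewise with $t'$ in place of $t$. As $n$ is arbitrary, $\rho\coloneqq\rho^{(t)}$ does not depend on $t\in\mathcal{H}$. Its determinant agrees with $\iota\eta\cdot\varepsilon^w$ on the stalks at $\mathcal{H}$, hence everywhere by Hilbert irreducibility.
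\end{proof}

The set $S$ depends on $\iota$. We now bound the bad primes of $\rho$ independently of $\iota$.

\begin{lem}\label{lem:dense}
Suppose $v\neq\ell$ is large in terms of $d$ and $[E_1:\Q]$. Let $Y\subset U_v$ be an open subset omitting at most $2d$ geometric points, and let $\tau\colon\pi_1(Y)\to\PGL_2(\Qb_\ell)$ be continuous. Suppose that for some $j\geq1$, the eigenvalue ratio of $\tau(\Frob_x)$ is $\iota z(x)^{\pm j}$ for all $x\in Y(\F_v)$. Then $\tau$ has Zariski dense geometric monodromy.
\end{lem}

\begin{proof}
Suppose not, and replace $\tau$ by its semisimplification. Its geometric monodromy group $H$ is then finite by \cite[Cor.~1.3.9]{Del80}. The elements $\tau(\Frob_x)$ for $x\in Y(\F_v)$ lie in one coset of $H$, so their $(|H|\cdot|\mathrm{Aut}H|)$-th powers coincide. Fixing $x_0\in Y(\F_v)$, we get $z(x)=\zeta_xz(x_0)^{\pm1}$ with $\zeta_x$ a root of unity. The degree of $\zeta_x$ is at most $4[E_1:\Q]$. So the number of values of $\theta$ on $Y(\F_v)$ is bounded in terms of $[E_1:\Q]$, contrary to Lemma~\ref{lem:equi}(1).
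\end{proof}

\begin{prop}\label{prop:good}
There is $v_1$, independent of $\iota$, such that for $v\geq v_1$ with $v\neq\ell$, the restriction of $\rho$ to $\pi_1(U_{\Q_v})$ factors through $\pi_1^{\mathrm{tame}}(U_v)$ and is isomorphic to $L_{v,\iota}$.
\end{prop}

\begin{proof}
Let $I$ be an inertia group for the Gauss valuation of $\Qb_v(t)$. It is a pro-$v$ group, since the value group is divisible. So $\rho(I)$ is a finite subgroup of $\SL_2$ of odd order, and is cyclic. We first show that it is trivial.

Suppose not. Put $V=\ad\rho$; then $V^I$ is a non-isotropic line for the Killing form. Extend $V$ by zero to $\mathbf{P}^1_{\Q_v}$, and let $\Psi$ be its complex of nearby cycles on $\mathbf{P}^1_{\Fb_v}$. The complex $\Psi[1]$ is perverse (\cite[\S4]{Ill}). So $\Psi^1\coloneqq H^1(\Psi)$ has finite support, $\Psi^0\coloneqq H^0(\Psi)$ has no section with finite support, and the other cohomology sheaves vanish. The sheaf $\Psi^0$ has generic stalk $V^I$. Its stalk is zero at the $d+1$ punctures, and also at the $b$ points of $U_{\bar v}$ where it is not lisse. The Grothendieck--Ogg--Shafarevich formula gives
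\[
3(1-d)=\chi_c(U_{\Qb_v},V)=\chi(\mathbf{P}^1_{\Fb_v},\Psi)\leq(1-d)-b.
\]
So $b\leq2d$. Let $Y\subset U_v$ be the complement of this Galois stable set of $b$ points. Let $\mathrm{Spec}\,\Lambda$ be the henselization along $Y$ of an affine open subscheme of $\cU_{\Z_v}$ with special fiber $Y$.

The rank one sheaf $\Psi^0$ on $Y_{\Fb_v}$ is orthogonal. It cuts out a cover of degree at most two, which lifts to a finite \'etale algebra $\Lambda'$ over $\Lambda\otimes\overline{\Z}_v$. By \cite{Gab}, a nonzero section of $\Psi^0$ over this cover comes from a section of $V$ over $\Lambda'[1/v]$. So $V^I$ is the space of invariants of the normal subgroup $\pi_1(\Lambda'[1/v])$ of $\pi_1(\Lambda[1/v])$. Therefore the projective image of $\pi_1(\Lambda[1/v])$ lies in the stabilizer $\mathbf{G}_m\rtimes\Z/2$ of this line.

Compose with the endomorphism of $\mathbf{G}_m\rtimes\Z/2$ given by the $j$-th power on $\mathbf{G}_m$, where $j$ is a large power of $v$. The image of the resulting homomorphism $\tau$ has order prime to $v$. By Abhyankar's lemma and purity, after a totally ramified algebraic extension of $\Q_v$, it extends across the special fiber and gives a representation of $\pi_1(Y)$. Each $x\in Y(\F_v)$ lifts to some $t\in\mathcal{H}$, and $\rho\circ s_t\cong\rho_t$ is unramified at $v$. So $\tau(\Frob_x)$ has eigenvalue ratio $\iota z(x)^{\pm j}$. This contradicts Lemma~\ref{lem:dense}.

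Thus $\rho(I)=1$, and by purity $\rho|_\Delta$ factors through $\pi_1^{\mathrm{tame}}(U_{\bar v})$. Choose $t\in\mathcal{H}$ with $v\nmid D(t)$. Since $\rho\circ s_t$ is unramified at $v$, the restriction of $\rho$ to $\pi_1(U_{\Q_v})=\Delta\rtimes s_t(G_{\Q_v})$ factors through $\pi_1^{\mathrm{tame}}(U_v)$. Lifting points to $\mathcal{H}$ again, we see that its traces on $\cU(\F_v)$ are $\iota a$. By Lemma~\ref{lem:dense} with $j=1$ and Theorem~\ref{thm:Dr}, it comes from a large cuspidal function. This function is $a$ by Lemma~\ref{lem:equi}(4).
\end{proof}

\begin{thm}\label{thm:converse}
For every modular trace datum, there are a multiple $M$ of $N$ and a compatible system $(L_\iota)$ with $L_\iota|_{U_v}\cong L_{v,\iota}$ for all $v\nmid M\ell$.
\end{thm}

\begin{proof}
Put $M=N\cdot v_1!$. By Proposition~\ref{prop:good} and purity, $\rho$ defines a lisse sheaf $L_\iota$ on $\cU[1/M\ell]$ with the required restrictions. It remains to see that the traces lie in a number field. Fix $\iota$. For $\sigma\in\mathrm{Gal}(\Qb/E_1)$, the sheaves $L_{\iota\sigma}$ and $L_\iota$ have the same determinant and, by Chebotarev's theorem, isomorphic adjoints. So they differ by a quadratic character of $\pi_1(\cU[1/M\ell])$. There are finitely many such characters, so the function $a$ on $\cU[1/M\ell]$ has finitely many conjugates. The remaining fiber $U_\ell$ contributes only a number field.
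\end{proof}

\section{Proof of main theorem}

Fix $D,N,r$. Let $\Lb_i$ be a sequence of $\Fb_{p_i}$-local systems satisfying the hypotheses of Theorem~\ref{thm:intro}, with $p_i\to\infty$. Choose embeddings $\iota_i\colon\Qb\to\Qb_{p_i}$ and a non-principal ultrafilter on the set of indices. ``Almost all $i$'' refers to this ultrafilter. A choice from a finite set is thus constant for almost all $i$, and an algebraic number which reduces to zero under almost all $\iota_i$ is zero.

\begin{prop}\label{prop:limit}
There is a compatible system $(L_\iota)$ such that $\Lb_i$ is the reduction of $L_{\iota_i}$ for almost all $i$.
\end{prop}

\begin{proof}
\emph{Stalks.} Let $\bar\rho_{i,t}$ be the stalk of $\Lb_i$ at an integer $t\geq t_0$, and suppose $p_i\nmid D(t)$ and $p_i>2r+2$. This representation is odd. Away from $p_i$, it is unramified outside $ND(t)$ and tame outside $N$. At $q\mid N$, the bound on wild inertia bounds the valuation of the different, hence the conductor. So its prime-to-$p_i$ conductor divides $N_1D(t)^2$ for a power $N_1$ of $N$ independent of $i$ and $t$.

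At $p_i$, it is torsion crystalline. By \cite{FL}, it has two weights $0\leq h\leq h'\leq r$, and its determinant is $\varepsilon^{h+h'}$ on inertia. If $h=h'$, then $\bar\rho_{i,t}\otimes\varepsilon^{-h}$ is unramified at $p_i$. If $h<h'$, this twist has Serre weight $h'-h+1$, and the projective image of inertia has order at least $(p_i-1)/r$. For fixed $t$, the pair $(h,h')$ is constant for almost all $i$.

\emph{Determinants.} The character $\det\Lb_i$ is determined by its restrictions to $\Delta$ and to $s_{t_0}(G_\Q)$. The first has bounded order by Lemma~\ref{lem:qu}, as $\Delta$ is generated by local monodromies. The second is $\varepsilon^w$, with $0\leq w\leq2r$, times a character of bounded conductor. So there are $w$ and a finite order character $\eta$ such that $\det\Lb_i$ is the reduction of $\iota_i\eta\cdot\varepsilon^w$ for almost all $i$. Since $\eta$ extends to $\cU[1/p_i]$ for infinitely many $i$, it extends to $\cU$.

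\emph{Fibers.} For each $v\nmid N$, the sheaf $\Lb_i|_{U_v}$ is tame and geometrically irreducible. By Theorems~\ref{thm:Dr} and \ref{thm:dJ}, there is a cuspidal function $a$ at $v$ such that
\begin{equation}\label{eq:fiber}
\Lb_i|_{U_v}\text{ is the reduction of }L_{v,\iota_i}\text{ for almost all }i.
\end{equation}

Suppose one of these functions is not large. Then the geometric image of $\Lb_i$ has bounded order for almost all $i$. By Schur's lemma, the projective image of $\pi_1(U)$ embeds in the automorphism group of the geometric image, so it too has bounded order. Hence $h=h'=w/2$ at $t_0$, and $\Lb_i\otimes\varepsilon^{-h}$ has image of bounded order. Its stalk at $t_0$ is unramified outside $ND(t_0)$. By Hermite's theorem and the finite generation of $\Delta$, it factors through a fixed finite quotient of $\pi_1(U)$. As the order of this quotient is prime to $p_i$ for large $i$, it is the reduction of a fixed representation over $\Qb$ for almost all $i$. Twisting by $\varepsilon^h$ proves the proposition in this case. From now on, all the cuspidal functions are large.

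\emph{Modularity.} We verify Definition~\ref{def:datum} by the argument of \cite[\S4]{Ser87}. Fix $t\geq t_0$. Suppose first that $\bar\rho_{i,t}$ is irreducible for almost all $i$. If $h<h'$, then $\bar\rho_{i,t}\otimes\varepsilon^{-h}$ comes from a newform of weight $h'-h+1$ and level dividing $N_1D(t)^2$, by \cite{KW} and \cite{Kis}. If $h=h'$, these results together with \cite[Thm.~4.5]{Edi} and \cite{CV} give a Katz cusp form of weight one and such a level. At a fixed level, Katz cusp forms of weight one lift to characteristic zero when $p_i$ is large, so \cite[Lem.~6.11]{DS} again gives a newform. There are finitely many newforms in question, so one of them, $f_t$, works for almost all $i$. By (\ref{eq:fiber}) and the description of the determinant, it satisfies (i).

Suppose next that $\bar\rho_{i,t}$ is reducible for almost all $i$. In the same way, its semisimplification is the reduction of $\chi_1\varepsilon^h\oplus\chi_2\varepsilon^{h'}$ for fixed Dirichlet characters of conductor dividing $N_1D(t)^2$. By (\ref{eq:fiber}), the Frobenius eigenvalues at $t\bmod v$ are $\chi_1(v)v^h$ and $\chi_2(v)v^{h'}$. Purity forces $h=h'$. The orders of $\chi_1,\chi_2$ on inertia are bounded independently of $t$: at $q\mid N$ by the conductor, and at other primes by Lemma~\ref{lem:qu}. The inertia groups generate $G_\Q^{\mathrm{ab}}$, so (ii) holds after enlarging $N_1$.

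\emph{Comparison.} Let $(L_\iota)$ and $M$ be given by Theorem~\ref{thm:converse}. Fix a prime $v\nmid M$ and a typical $t$. By (\ref{eq:fiber}), for almost all $i$ the reduction of $L_{\iota_i}$ agrees with $\Lb_i$ on $U_v$, hence on $\Delta$. By Schur's lemma, the two differ by a character $\psi_i$ of $G_\Q$. Their stalks at $t$ are both the residual representation of $f_t$ twisted by $\varepsilon^h$. For large $p_i$, this representation has no nontrivial self-twist by \cite[Thm.~2.1]{Rib}. So $\psi_i=1$ for almost all $i$.
\end{proof}

There are only countably many compatible systems. Indeed, $w$, $\eta$ and the cuspidal function at one good prime determine a system up to a quadratic Dirichlet character. Enumerate them. If Theorem~\ref{thm:intro}(1) failed, we could choose $\Lb_i$ with $p_i>i$ which is not the reduction of a member of any of the first $i$ systems. This contradicts Proposition~\ref{prop:limit}, so (1) holds.

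For (2), we use the following result, which we state in terms of Tate modules.

\begin{thm}[cf.~\cite{KYZ}]\label{thm:KYZ}
Let $L$ be a geometrically irreducible lisse $\Qb_\ell$-sheaf of rank two with determinant $\varepsilon$ on a smooth affine curve over a number field. Suppose that $L$ extends to an integral model, has Frobenius traces in a number field, and has infinite local monodromy at some puncture. Then $L$ is a direct summand of the $\Qb_\ell$-Tate module of an abelian scheme over the curve.
\end{thm}

\begin{prop}\label{prop:abelian}
Let $(L_\iota)$ be a compatible system, one of whose members has infinite local monodromy at a puncture. Then there are an integer $m$ and an abelian scheme $A\to U$ of $\GL_2$-type such that every $L_\iota(-m)$ is a direct summand of $V_\ell(A)\otimes\Qb_\ell$.
\end{prop}

\begin{proof}
Fix such a member $L_\iota$; its geometric monodromy is dense in $\PGL_2$. Let $E$ be a number field containing the traces and the square roots of the values of $\eta$. Take a large $v$ modulo which $D$ splits. At the puncture of $U_v$, a lift $\phi$ of Frobenius has eigenvalues $\iota\alpha$ and $v\cdot\iota\alpha$, where $\alpha^2=\eta(\phi)v^{w-1}$. Its trace lies in $\iota E$, by the compatibility of local representations (\cite[Thm.~9.8]{Del73}). So $v^{w-1}$ is a square in $E$ for infinitely many $v$, and $w=2m+1$ is odd.

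Apply Theorem~\ref{thm:KYZ} to the pullback of $L_\iota(-m)$ to the finite \'etale cover of $U$ cut out by $\eta$. Take the Weil restriction to $U$ of the resulting abelian scheme, and let $A$ be a simple isogeny factor whose Tate module contains $L_\iota(-m)$. Then $\mathrm{End}(A)\otimes\Q$ is a division algebra, say with center $K$ and index $e$. By Faltings' theorem,
\[
V_\ell(A)\otimes\Qb_\ell=\bigoplus_{\tau\colon K\to\Qb_\ell}W_\tau^{\oplus e}
\]
with the $W_\tau$ irreducible and of equal rank. One of them is $L_\iota(-m)$, so $\dim A=e[K:\Q]$. The division algebra acts on $H_1(A_{t_0}(\mathbf{C}),\Q)^+$, which has dimension $\dim A$. Hence $e^2\mid e$, so $e=1$ and $A$ is of $\GL_2$-type. The Frobenius traces of $V_\ell(A)$ over $K\otimes\Q_\ell$ lie in $K$ and do not depend on $\ell$. The assertion for the other members follows from Chebotarev's theorem.
\end{proof}

Apply Proposition~\ref{prop:abelian} to each system in our finite list which satisfies its hypothesis, and replace $A$ by an isogenous abelian scheme on which $\cO_K$ acts. Let $\Lb$ be as in Theorem~\ref{thm:intro}(2), with lift $L_\iota$ and $p>2d+1$. If the local monodromy of $L_\iota$ were finite, it would have an eigenvalue of order divisible by $p$, contrary to Lemma~\ref{lem:qu}. So it is infinite, and $\Lb\cong(A[\mathfrak{p}]\otimes_{\cO_K/\mathfrak{p}}\Fb_p)(m)$ by the Brauer--Nesbitt theorem. We have proved:

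\begin{thm}\label{thm:main}
Fix $D,N,r$. For all large $p$, every odd geometrically irreducible rank two $\Fb_p$-local system on $U$ of level $N$, torsion crystalline with Hodge--Tate weights in $[0,r]$, is the reduction of a member of one of finitely many compatible systems. If one of its local monodromies has order divisible by $p$, it is a Tate twist of $A[\mathfrak{p}]\otimes\Fb_p$ for one of finitely many abelian schemes $A\to U$ of $\GL_2$-type. Neither finite list depends on $p$.
\end{thm}

\section{Universal deformation ring}

Let $\Lb$ be as in Theorem~\ref{thm:main}, defined over a finite field $k$, and let $L=L_\iota$ be its lift. For $p$ large, the order of $\eta$ is prime to $p$, so $\det L$ takes values in $W(k)^\times$. By \cite[Thm.~2.3]{dSL}, the deformations of $\Lb$ as a representation of $\pi_1(U)$ with determinant $\det L$ are represented by a pro-artinian $W(k)$-algebra $R_{\Lb}$. We impose no condition at $p$ or at any other prime.

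\begin{prop}\label{prop:tangent}
For $p$ large, $H^1(\pi_1(U),\ad\Lb)=0$.
\end{prop}

\begin{proof}
Fix a prime $v$ which is good for all the systems in the finite list. Since $H^0(\Delta,\ad\Lb)=0$, inflation-restriction and tame specialization give an injection
\[
H^1(\pi_1(U),\ad\Lb)\hookrightarrow H^1(U_{\bar v},\ad\Lb)^{\Frob_v}.
\]
Let $L^\circ$ be a lattice in $L$. As $U_{\bar v}$ is an affine curve and $H^0(U_{\bar v},\ad\Lb)=0$, the module $H^1(U_{\bar v},\ad L^\circ)$ is free and reduces to $H^1(U_{\bar v},\ad\Lb)$. By duality, the determinant of $1-\Frob_v$ on this module is computed from the $L$-function of $\ad L|_{U_v}$. So it is $\iota c$ for an algebraic number $c$ depending only on the compatible system. The weights of $H^1(U_{\bar v},\ad L)$ are at least one by \cite{Del80}, so $c\neq0$. Hence $\iota c$ is a unit for $p$ large, and there are no invariants.
\end{proof}

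\begin{thm}\label{thm:ring}
For $p$ large, $R_{\Lb}=W(k)$ and the universal deformation is a lattice in $L$. Every $\Qb_p$-local system on $U$ lifting $\Lb$ is a twist of $L$ by a character of $G_\Q$. If a local monodromy of $\Lb$ has order divisible by $p$, then the universal deformation is crystalline, and up to Tate twist it is a summand of the Tate module of an abelian scheme.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:tangent}, $R_{\Lb}$ is a quotient of $W(k)$. The lift $L$ gives a point of characteristic zero, so $R_{\Lb}=W(k)$.

Let $L'$ be any lift. The character $\det L'/\det L$ has pro-$p$ image, and its restriction to $\Delta$ has bounded order by Lemma~\ref{lem:qu}. So for $p$ large it is the square of a residually trivial character $\psi$ of $G_\Q$. Then $L'\otimes\psi^{-1}$ is a point of $R_{\Lb}$, and is isomorphic to $L$. The last assertion follows from Proposition~\ref{prop:abelian}, since each of the finitely many abelian schemes extends to $\cU_{\Z_p}$ for $p$ large.
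\end{proof}

\begin{rem}
In the last case, the crystalline locus of \cite{Moo} contains the whole global deformation space. If a lift $L\otimes\psi$ has a de Rham stalk, then $\psi$ is de Rham, hence a power of $\varepsilon$ times a character of finite order. So the relative Fontaine--Mazur conjecture holds for all lifts of $\Lb$ on $U$.
\end{rem}

\end{document}
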